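\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bff}{\mathbf{f}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title[Hyperbolic Components of Disjoint Type]{On Boundedness and Obstructed Boundaries of Hyperbolic Components of Disjoint Type}
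\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in every degree, which hyperbolic components of disjoint type are bounded in the moduli space of rational maps. Such a component is unbounded exactly when some union of rotational internal rays of its center separates the sphere. We also find all limits of the attracting multipliers along divergent sequences. This proves the description of the obstructed boundary conjectured by Dudko and Luo, shows that this boundary consists of finitely many explicit pieces, and gives an analogue of Thurston's double limit theorem.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Thurston's compactness theorem and his double limit theorem express the principle that Kleinian groups diverge only for topological reasons. McMullen \cite{McM95} proposed that the same principle governs rational maps, and Milnor \cite{Mil93} asked how one can decide whether a hyperbolic component is bounded.

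Lodge, Luo and Mukherjee \cite{LLM22} answered this question for the pared deformation spaces of critically fixed anti-rational maps, in terms of a graph of internal rays. Paring leaves only geometrically finite limits. In this paper we give an answer of the same kind for entire hyperbolic components of disjoint type, where Siegel limits, Cremer limits and tangential approaches to parabolic maps all occur. We establish the following.
\begin{itemize}
\item (Boundedness.) A component of disjoint type is bounded if and only if none of its \emph{ray graphs} separates the sphere (see Theorem \ref{thm:bdd}).
\item (Divergence.) The limits of multipliers along divergent sequences form the closure of the set of multipliers with a separating ray graph (see Theorem \ref{thm:obs}).
\item (Finiteness.) This closure is a finite union of pieces of two explicit kinds (see Theorem \ref{thm:fin}).
\end{itemize}

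\subsection*{Components of disjoint type and their ray graphs}
Let $\mathcal{M}_d=\Rat_d/\mathrm{PSL}_2(\C)$, where $d\geq2$, and put $m=2d-2$. A hyperbolic component $\cH\subset\mathcal{M}_d$ is of \emph{disjoint type} if its maps have $m$ attracting cycles. It contains a unique postcritically finite map $\cR$, its \emph{center}. We denote the critical points of $\cR$ by $c_1,\dots,c_m$, their periods by $k_j$, and the Fatou components containing them by $U_j$. Once the cycles are labeled, their multipliers $\lambda=(\lambda_1,\dots,\lambda_m)$ range over the whole polydisk $\D^m$ \cite{Mil12}.

Each Fatou component $V$ of $\cR$ is mapped conformally onto some $U_j$ by the first iterate (possibly the identity) that takes it there. The return map of $U_j$ is conjugate to $z^2$. This gives a canonical Riemann map $\psi_V:\D\to V$, which extends continuously to $\Sone=\R/\Z$. The images of closed radii are the \emph{internal rays} of $V$.

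For $\theta\in\Q/\Z$, let $A_\theta\subset\R/\Z$ be the unique cycle on which angle doubling preserves the cyclic order and has rotation number $\theta$ \cite{BS94}. For instance, $A_0=\{0\}$ and $A_{1/3}=\{\frac17,\frac27,\frac47\}$.

\begin{defn}
A \emph{profile} is a point $p\in\overline{\D}^m$. Its \emph{ray graph} $\Gamma(p)$ is the union of the following internal rays: whenever $p_j=e^{2\pi i\theta}$ is a root of unity, take the rays with angles in $A_\theta$ in every component of the cycle of $U_j$. We call $p$ \emph{separating} if $\Gamma(p)$ contains a Jordan curve.
\end{defn}

\subsection*{A criterion for boundedness}
\begin{theorem}\label{thm:bdd}
A hyperbolic component of disjoint type is bounded in $\mathcal{M}_d$ if and only if no profile is separating.
\end{theorem}

For example, suppose that the periodic Fatou components of $\cR$ are Jordan domains, and that the incidence graph of these components and their contact points is a forest. Then $\cH$ is bounded. Sierpi\'nski carpets have no contact points, so this includes the boundedness theorem of Dudko and Luo \cite{DL25}.

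\subsection*{The obstructed boundary}
Following \cite{DL25}, a profile $p$ is \emph{obstructed} if some sequence in $\cH$ diverges in $\mathcal{M}_d$ while its multipliers tend to $p$. The obstructed profiles form a closed set $\partial^\infty\cH$, which is empty exactly when $\cH$ is bounded. Theorem \ref{thm:bdd} is therefore a consequence of our main result.

\begin{theorem}\label{thm:obs}
For every hyperbolic component $\cH$ of disjoint type, $\partial^\infty\cH$ is the closure of the set of separating profiles.
\end{theorem}

Dudko and Luo \cite[\S 1.4]{DL25} conjectured that $\partial^\infty\cH=\overline{\partial^\infty_\Q\cH}$, where $\partial^\infty_\Q\cH$ consists of the obstructed profiles whose unimodular coordinates are all roots of unity. Theorem \ref{thm:obs} proves this equality, since a separating profile stays separating when its other coordinates are moved into $\D$.

We remark that the closure is needed even at roots of unity. For $\cR(z)=z^2$, the separating profiles are the pairs $(\zeta,\bar\zeta)$ where $\zeta\neq1$ is a root of unity, and $(1,1)$ is obstructed as well.

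The proof gives more than the conjecture predicts.

\begin{theorem}\label{thm:fin}
The set $\partial^\infty\cH$ is a finite union of sets of the following two kinds:
\begin{enumerate}
\item $\{p: p_j=\omega_j \text{ for all } j\in S\}$, where $S\subset\{1,\dots,m\}$ is non-empty and the $\omega_j$ are roots of unity;
\item $\{p: p_j\in K,\ p_jp_{j'}=1\}$, where $j\neq j'$ and $K$ is the unit circle or a closed arc of it whose endpoints are roots of unity.
\end{enumerate}
\end{theorem}

Thus irrational rotation numbers obstruct only in opposite pairs, as the two laminations do in the double limit theorem. In particular, we get a realization theorem with no hypothesis on $\cH$ and no Diophantine condition.

\begin{cor}
Suppose that no $p_j$ is a root of unity and that $p_jp_{j'}\neq1$ for $j\neq j'$. Then every sequence in $\cH$ whose multipliers tend to $p$ has a convergent subsequence. The limit has $2d-2$ non-repelling cycles, with multipliers $p_1,\dots,p_m$.
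\end{cor}

The last assertion holds because periodic points collide only at parabolic points.

\subsection*{Outline of the paper}
Divergence in $\cH$ can be realized along an algebraic arc $f_t$ with $t\to0$. Along such an arc the sphere degenerates at the rate $\log(1/t)$, and the Blaschke products of the Fatou components degenerate no faster. Estimates at this one scale therefore suffice, and no a priori bounds are needed.

In \S\ref{sec:bl}, we prove these estimates for Blaschke products. In \S\ref{sec:be}, we study the limiting map on the Berkovich line, where a count of critical points turns out to be an equality. In \S\ref{sec:ob}, we transport the degeneration to the dynamical plane of $\cR$ as a Sobolev function, find a separating graph, and prove the theorems.

\subsection*{Notes and references}
That pinching a separating graph produces divergence goes back to Petersen \cite{Pet99}, Makienko \cite{Mak00} and Tan \cite{Tan02}; we include a proof in the form we need. Convergence criteria for geometrically finite degenerations appear in \cite{CT18,Luo22,LLM22}.

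Epstein \cite{Eps00} proved that quadratic components of disjoint type with no attracting fixed point are bounded, using his refined Fatou--Shishikura inequality \cite{Eps99}. Nie and Pilgrim \cite{NP20,NP22} obtained analogous results for quartic Newton maps and for bicritical maps. We borrow their plan of combining this inequality with Berkovich dynamics and with the semi-algebraicity of $\cH$, which Milnor \cite{Mil14} observed. We assign critical points to rescaling limits as Kiwi \cite{Kiw15} does.

The closest earlier work is \cite{DL25}, which treats the Sierpi\'nski case in all degrees by pseudo-Siegel a priori bounds. It reports an independent approach of Kahn to Sierpi\'nski components. It also announces a sequel deducing the conjecture above from those bounds; to our knowledge, the sequel has not appeared. Our proof is independent of that method. It does not give the control of postcritical sets obtained in \cite{DL25}, nor the renormalization statement attached there to the conjecture, and it does not apply to components of other types.

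\section{Degeneration of quadratic Blaschke products}\label{sec:bl}

The return map of each periodic Fatou component is a quadratic Blaschke product. In this section, we consider functions of small Dirichlet energy on the disk. Our goals are
\begin{itemize}
\item to bound their boundary values in the angle coordinate (Lemma \ref{lem:layer});
\item to recover these values from the preimages of the fixed point (Lemma \ref{lem:trace}), and to locate those preimages (Lemmas \ref{lem:caps} and \ref{lem:arcs}).
\end{itemize}

Throughout the paper, sequences are indexed by $n$, and the index is usually omitted. Limits are taken along a fixed non-principal ultrafilter, and assertions are meant to hold for a set of $n$ in this ultrafilter. Constants do not depend on $n$.

\subsection{Preliminary estimates}
Let $L=L_n\to\infty$, and consider a sequence
$$
B(z)=e^{i\varphi}z\,\frac{r-z}{1-rz},\qquad 0\le r<1,\qquad \delta:=1-r\geq e^{-CL}.
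$$
The critical point $c\in[0,r]$ satisfies $\delta\le(1-c)^2\le2\delta$, and $B([0,r])=e^{i\varphi}[0,c^2]$. Let $\eta:\R/\Z\to\Sone$ be the orientation preserving conjugacy from doubling to $B$. A direct computation gives
\begin{equation}\label{eq:rot}
|B(z)-e^{i\varphi}z|\le 4\delta/|1-z|\qquad\text{on }\overline{\D}.
\end{equation}
Write $d_\D$ for the hyperbolic distance. By \eqref{eq:rot} and the Schwarz lemma,
\begin{equation}\label{eq:hyp}
d_\D(B^l(z),e^{il\varphi}z)\le Cl\qquad\text{for } |z|\le c .
\end{equation}

We denote the Dirichlet integral of $\chi\in C(\overline{\D})$ by $D(\chi)$, and the harmonic extension of $\chi|_{\Sone}$ by $\widetilde\chi$. Thus $D(\widetilde\chi)\le D(\chi)$. We use the following standard facts.
\begin{itemize}
\item[(H1)] $|\widetilde\chi(z)-\widetilde\chi(z')|^2\le C(1+d_\D(z,z'))\int_N|\nabla\widetilde\chi|^2$, where $N$ is the hyperbolic unit neighborhood of the geodesic $[z,z']$.
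\item[(H2)] $\widetilde\chi(z)$ differs by $O(D(\chi)^{1/2})$ from the mean of $\chi$ on the hyperbolic unit ball about $z$.
\item[(H3)] Fix $l$. If $z'$ is at bounded distance from $B^l(z)$, then $z'$ has a $B^l$-preimage at bounded distance from $z$.
\item[(H4)] If a holomorphic self-map of $\D$ fixes $0$ and moves $z$ a bounded distance, then it moves every point of $[0,z]$ a bounded distance (cf.\ \cite[\S 2]{LLM22}).
\end{itemize}

\begin{lem}\label{lem:layer}
Let $h$ be the harmonic extension of $\chi\circ\eta$, and let $E_k=\{2^{-k}\le 1-|z|\le2^{1-k}\}$ for $k\geq1$. Then
$$\int_{E_k}|\nabla h|^2\le CkL\,D(\chi).$$
\end{lem}
\begin{proof}
Let $\nu$ be the pull-back under $\eta\times\eta$ of the measure $|dx||dy|/|x-y|^2$. The complement of the diagonal is tiled by the products $I\times I'$ of non-adjacent dyadic intervals of equal length $2^{-l}$ whose parents are adjacent.

We claim that $\nu(I\times I')\le CL$. For any non-adjacent pair with $l\le3$, this holds because $|B'|\le3/\delta$, so that $\eta(I)$ and $\eta(I')$ are at distance at least $\delta^3/C$. For $l>3$, the map $B^{l-3}$ sends $\eta(I)\times\eta(I')$ injectively onto such a product with $l=3$. It does not decrease the measure, by Julia's inequality $|B(x)-B(y)|^2\le|B'(x)B'(y)||x-y|^2$. The claim follows.

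Let $u$ be a trigonometric polynomial of degree at most $2^k$. By Douglas' formula, the harmonic extension of $u\circ\eta^{-1}$ has energy
$$
C\iint|u(a)-u(b)|^2d\nu\le CL\sum_l\sum_{|I|=2^{-l}}(\osc_{7I}u)^2\le CLk2^k\|u\|_2^2 .
$$
Indeed, by Bernstein's inequality the inner sum is $O(2^k\|u\|^2_2)$ for $l\le k$, and $O(2^{2k-l}\|u\|_2^2)$ for $l>k$. Stokes' formula now gives
$$
\Big|\int(\chi\circ\eta)\,du\Big|^2=\Big|\int\chi\,d(u\circ\eta^{-1})\Big|^2\le CLk2^kD(\chi)\|u\|_2^2 .
$$
Hence the Fourier coefficients $a_j$ of $\chi\circ\eta$ satisfy $\sum_{|j|\le2^k}j^2|a_j|^2\le Ck2^kLD(\chi)$ for all $k$. The lemma follows, since $\int_{E_k}|\nabla h|^2\le C2^{-k}\sum_jj^2|a_j|^2e^{-|j|2^{-k}}$.
\end{proof}

\begin{defn}
A sequence $\chi$ in $C(\overline{\D})$ is \emph{slow} if it is uniformly bounded and $D(\chi)=O(1/L)$. A \emph{precenter} is a sequence of points of $B^{-k}(0)$, where $k$ does not depend on $n$.
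\end{defn}

\begin{lem}\label{lem:trace}
If $\chi$ is slow and $\widetilde\chi(z)\to0$ for every precenter $z$, then $\chi\circ\eta\to0$ in $L^1(\R/\Z)$.
\end{lem}
\begin{proof}
Let $g$ be the harmonic extension of $|\chi|$. It is slow, and it tends to $0$ at every precenter, by (H1) and by (H2) applied to $|\widetilde\chi|$. Put $g_k(z)=2^{-k}\sum_{B^k(z')=z}g(z')$. This function is harmonic, and $D(g_k)\le2^{-k}D(g)$ by the Cauchy--Schwarz inequality. We have $g_{k+1}(0)=\frac12(g_k(0)+g_k(r))$ and $d_\D(0,r)=O(L)$. So (H1) gives
$$|g_{k+1}(0)-g_k(0)|\le C2^{-k/2}.$$

Now $g_k(0)$ is the integral of $|\chi|$ against $2^{-k}|(B^k)'||dz|/2\pi$. This measure gives mass $2^{-k}$ to $\eta(I)$ for each dyadic interval $I$ of length $2^{-k}$. So for fixed $n$, we have $g_k(0)\to\int|\chi\circ\eta|$ as $k\to\infty$. Therefore $\int|\chi\circ\eta|\le g_k(0)+C2^{-k/2}$. Take the limit in $n$, and then in $k$.
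\end{proof}

\subsection{The tree of precenters}
An \emph{edge} of level $l$ is a lift of the path $[0,r]$ under $B^l$, where $l$ does not depend on $n$. It is \emph{central} if it starts at $0$. By induction, each point of $B^{-k}(0)$ is joined to $0$ by a chain of edges of levels less than $k$. We set
$$
\zeta_l=e^{-il\varphi},\qquad \Delta_l(s)=\{z\in\overline{\D}:|z-\zeta_l|\le s\}.
$$

\begin{lem}\label{lem:caps}
Suppose that $1-c\le s\to0$, and fix $k$. There is a constant $K$ such that $X=\bigcup_{0\le l<k}\Delta_l(Ks)$ has the following properties.
\begin{enumerate}
\item Every non-central edge of level $l<k$ lies in $X$. A central edge of level $l<k$ consists of a piece at bounded hyperbolic Hausdorff distance from $\zeta_l[0,1-s]$, followed by a piece in $X$.
\item If $J\subset\Sone\setminus X$ is an arc of length at most $\pi$, then $|\eta^{-1}(J)|\le2^{-k}$.
\end{enumerate}
\end{lem}
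\begin{proof}
Since $\delta\le s^2$, induction on \eqref{eq:rot} gives $K_0$ such that
\begin{equation}\label{eq:near}
|B^l(z)-e^{il\varphi}z|\le s\quad\text{for } l\le k \text{ and } z\notin \textstyle\bigcup_{l'<k}\Delta_{l'}(K_0s).
\end{equation}
Put $K=K_0+3$. Suppose that an edge of level $l$ contains a point $z\notin X$. Then $x=B^l(z)$ is at most $1-(K-1)s$. Follow the edge as $x$ decreases to $0$. As long as \eqref{eq:near} applies, the edge is within $s$ of $\zeta_lx$, and so at distance more than $K_0s$ from $\Sone$. Hence \eqref{eq:near} applies all the way. The edge thus starts at a zero of $B^l$ within $s$ of the origin, and this zero is $0$. This proves (1).

For (2), the estimate \eqref{eq:near} shows that $B^k$ is injective on $J$.
\end{proof}

\begin{lem}\label{lem:arcs}
Suppose that $1-c\le s$, $s'/s\to\infty$ and $s'\to0$. Let $I_l$ be the limit of the arcs $\eta^{-1}(\Delta_l(s')\cap\Sone)$.
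\begin{enumerate}
\item Suppose that $|e^{i\varphi}-e^{2\pi i\theta}|\le s$, where $\theta$ is rational with denominator $q$. Then $I_0,\dots,I_{q-1}$ are the arcs into which $A_\theta$ cuts $\R/\Z$, and $|I_l|=2^{-l-1}/(1-2^{-q})$.
\item Suppose that $|\zeta_l-\zeta_{l'}|/s'\to\infty$ whenever $l\neq l'$. Then the arcs $I_l$, $l\geq0$, have disjoint interiors, $|I_l|=2^{-l-1}$, and doubling maps $I_{l+1}$ onto $I_l$.
\end{enumerate}
In both cases, the arcs are the same for all $s'$ satisfying the hypotheses.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:caps}(2) with $k$ arbitrarily large. It shows that the arcs do not depend on $s'$ and that their lengths add up to $1$. By \eqref{eq:rot}, $B$ maps $\Delta_{l+1}(s')\cap\Sone$ injectively onto an arc that contains $\Delta_l(s'/2)\cap\Sone$ and lies in $\Delta_l(2s')$; in case (1) we assume here that $l+1<q$. So doubling maps $I_{l+1}$ onto $I_l$ and $|I_l|=2|I_{l+1}|$. This determines the lengths.

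In case (1), the endpoints of the arcs are the limits of $\eta^{-1}$ at the $q$ points midway between consecutive $q$-th roots of unity. Near these points, $B$ converges to the rotation by $\theta$. So the endpoints form the cycle $A_\theta$.
\end{proof}

\section{Degeneration along algebraic arcs}\label{sec:be}

In this section, we fix an obstructed profile $p$ and associate to it a map on the Berkovich line. Our goals are
\begin{itemize}
\item to account for all critical points of this map (Proposition \ref{prop:count});
\item to describe the limit of the geodesic from each attracting point to its critical point (Lemma \ref{lem:hair}).
\end{itemize}

\subsection{The limiting map}
Consider the tuples $(f,\alpha_1,\dots,\alpha_m)$, where $f\in\Rat_d$ and the $\alpha_j$ lie in distinct attracting cycles of periods $k_j$. They form a semi-algebraic set. Its component $\widetilde\cH$ containing $(\cR,c_1,\dots,c_m)$ is semi-algebraic and projects onto $\cH$. By a labeling of the cycles, we mean a lift to $\widetilde\cH$. The space $\mathcal{M}_d$ is an affine variety \cite{Sil98}, so divergence is detected by finitely many regular functions. It follows from the Tarski--Seidenberg theorem that $\partial^\infty\cH$ is semi-algebraic.

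By curve selection \cite{BCR98}, there is a semi-algebraic arc $(f_t,\alpha_j(t))$ in $\widetilde\cH$ which diverges in $\mathcal{M}_d$ as $t\to0^+$ and satisfies $\lambda(t)\to p$. Its coordinates lie in the algebraically closed field $\Bbbk$ of convergent Puiseux series. So does the critical point in the Fatou component of $\alpha_j$, which we again call $c_j$. After a conjugation over $\Bbbk$, we may assume that $\infty$ is a repelling fixed point of each $f_t$.

Let $\LL$ be the completion of $\Bbbk$ for the norm with $\|t\|=e^{-1}$. The family $f_t$ defines a map $\bff$ of degree $d$ on the Berkovich projective line over $\LL$. Since $f_t$ diverges, $\bff$ does not have potentially good reduction. So the convex hull $\cT$ of its Julia set is not a point.

We recall the facts we need; see \cite{BR10,RL03} and \cite[\S\S1--2]{Kiw14}. The \emph{directions} at a point are the components of its complement. The type II point given by a center $a\in\Bbbk$ and a radius $\|t^e\|$ carries the rescaled coordinate $(z-a(t))/t^e$, which identifies its directions with a Riemann sphere.
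\begin{itemize}
\item[(B1)] At a type II point, $\bff$ acts on directions by a rational \emph{tangent map}. All but finitely many directions are \emph{good}, that is, mapped onto directions. The others are \emph{bad}, and are mapped onto the whole line. In the rescaled coordinates, $f_t$ converges to the tangent map away from the bad directions.
\item[(B2)] A periodic Julia point not of type I has type II. Either the tangent map $g$ of its first return has degree at least two, or $g$ has degree one and some bad direction has an infinite orbit. We call its cycle \emph{nonlinear} or \emph{linear} accordingly. Periodic points of type III have local degree one.
\item[(B3)] A periodic Fatou component $\Omega$ which is not attracting is a \emph{Rivera domain}: its return map $F$ is bijective, and $\partial\Omega$ is a finite set of periodic Julia points of type II. Counted with multiplicity, the number of type I fixed points of $F^l$ in $\Omega$ is
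$$
2+\sum_{x\in\partial\Omega,\ F^l(x)=x}(m_x-2).
$$
Here $m_x$ is the multiplicity of the direction of $\Omega$ as a fixed point of the tangent map of $F^l$ at $x$.
\item[(B4)] The iterated preimages of a non-exceptional point accumulate on the whole Julia set.
\item[(B5)] (Riemann--Hurwitz.) A component of the preimage of an open disk, with degree $e$ and $b\le e$ boundary points, contains $e+b-2$ critical points.
\end{itemize}

\subsection{Counting critical points}
Following Epstein, we give each cycle of a complex rational map a \emph{weight}. It is $0$ for repelling and superattracting cycles, and $1$ for the other attracting cycles and for irrationally indifferent cycles. At a parabolic cycle whose multiplier has order $q$, an iterate with multiplier $1$ has multiplicity $\mu=\nu q+1$ and some residue index $\iota$. The weight is $\nu+1$ if $\operatorname{Re}\iota\geq\mu/2$, and $\nu$ otherwise. This does not depend on the iterate.

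\begin{theorem}[{\cite[Theorem 1]{Eps99}}]\label{thm:eps}
For a rational map of degree at least two, the total weight of the cycles is at most the number of grand orbits that contain a critical point with infinite forward orbit.
\end{theorem}

Let $\cO$ be a cycle of type II Julia points of $\bff$. A \emph{wandering disk} at $\cO$ is a direction at a point of $\cO$ whose forward orbit is infinite and consists of good directions. It is a Fatou component. We say that $\cO$ \emph{captures} a critical point if the orbit of that point enters a wandering disk at $\cO$. We call the cycles of the $\alpha_j$ \emph{marked}.

\begin{prop}\label{prop:count}
Each $c_j$ with $p_j\neq0$ is captured by some cycle. Moreover:
\begin{enumerate}
\item Suppose that there is no linear cycle. Then $\bff(\cT)\subset\cT$, and at a periodic type II point, every direction with infinite orbit is disjoint from $\cT$.
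\item A linear cycle $\cO$ captures exactly two critical points. They lie in an annular Fatou component $W$ that has a boundary point in $\cO$ and is mapped with degree two onto a wandering disk at $\cO$. One of the following holds.
\begin{itemize}
\item (Rotation case.) The map $g$ is an irrational rotation. Each of its two fixed directions is a Rivera domain containing exactly one marked point.
\item (Translation case.) The map $g$ is a translation. Its fixed direction enters a Rivera domain $\Omega$ whose return map $F$ acts transitively on $\partial\Omega$. There are exactly two marked points in $\Omega$, and $F$ fixes both.
\end{itemize}
\end{enumerate}
\end{prop}
\begin{proof}
Let $S=\{j:p_j\neq0\}$. If $j\notin S$, then $\|\lambda_j\|<1$, and the Blaschke model satisfies $|B^l(c)|\le|3\lambda_j|^{l}$. By the Koebe theorem, $c_j$ is then attracted to the cycle of $\alpha_j$ over $\LL$. Writing $n(\cO)$ for the number of critical points captured by $\cO$, we get $\sum_\cO n(\cO)\le|S|$. Let $\gamma(\cO)$ be the total weight of the cycles of $g$.
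\smallskip

\noindent\textbf{Claim 1:} $\gamma(\cO)\le n(\cO)$.
\begin{proof}[Proof of Claim 1]
Group the directions at $\cO$ with infinite orbits into \emph{tails}, two being in the same tail if their orbits meet. Each such orbit eventually consists of wandering disks.

Suppose that a tail contains a bad direction, and choose one that is followed only by good directions. The next direction is a wandering disk. The component $W$ of its preimage that begins in the bad direction is not a disk. By (B5), $W$ contains at least two critical points, so the tail captures at least two. If a tail has no bad direction but contains a critical point of a tangent map, it captures at least one, again by (B5).

For nonlinear $\cO$, the claim now follows from Theorem \ref{thm:eps}. For linear $\cO$, we have $n(\cO)\geq2$ by (B2). A M\"obius map of infinite order has total weight at most $2$, with equality only for irrational rotations and translations.
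\end{proof}

For $j\in S$, the point $\alpha_j$ is indifferent over $\LL$, so it lies in a Rivera domain $\Omega$. Let $F$ be the return map of $\Omega$, and let $n(\Omega)$ be the number of marked cycles meeting $\Omega$. Suppose that $\partial\Omega$ consists of $b$ orbits of $F$. For each of them, the directions towards $\Omega$ determine a cycle of a map $g$. Let $\gamma(\Omega)$ be the sum of these $b$ weights.
\smallskip

\noindent\textbf{Claim 2:} $n(\Omega)\le\gamma(\Omega)$.
\begin{proof}[Proof of Claim 2]
Let $G=F^N$ with $N$ sufficiently divisible. Then $G$ fixes pointwise the tree spanned by $\alpha_j$ and $\partial\Omega$. If $\Omega$ is not a disk, this tree has branch points in $\Omega$. At each of them the tangent map of $G$ is a M\"obius map fixing three directions, so it is the identity. The multiplier of the tangent map is constant along each edge of the tree. Hence $G$ has multiplier $1$ at every boundary direction.

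So if some boundary direction is not parabolic, then $\Omega$ is a disk. In this case $n(\Omega)=1$ by (B3). The direction has multiplier $p_j$, so $\gamma(\Omega)=1$.

Otherwise, let $\nu_1,\dots,\nu_b$ be the invariants of the parabolic cycles. Averaging (B3) over $l=1,\dots,N$ and applying Burnside's lemma to the marked points gives
\begin{equation}\label{eq:burn}
n(\Omega)\le2+\sum_{h=1}^b(\nu_h-1).
\end{equation}
This proves the claim, unless $b=1$ and equality holds. In that case, all type I fixed points of $G$ in $\Omega$ are marked. They are attracting for $f_t$, so their indices have real part greater than $1/2$. Apply the residue theorem on a small circle about the direction of $\Omega$ in the sphere at each $x\in\partial\Omega$. It shows that the sum of these indices tends to $1+\sum_x(\iota_x-1)$, where $\iota_x$ is the index of the direction. By (B3),
$$
1+\sum_x(\operatorname{Re}\iota_x-1)\geq1+\sum_x(m_x/2-1).
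$$
As $b=1$, the terms do not depend on $x$. So $\operatorname{Re}\iota_x\geq m_x/2$, and $\gamma(\Omega)=\nu_1+1=n(\Omega)$.
\end{proof}

Summing over the cycles of Rivera domains that contain marked points, we obtain
$$
|S|=\sum n(\Omega)\le\sum\gamma(\Omega)\le\sum_\cO\gamma(\cO)\le\sum_\cO n(\cO)\le|S|.
$$
So equality holds everywhere. In particular, each $c_j$ with $j\in S$ is captured.

At a nonlinear cycle, each tail now captures at most one critical point. So it has no bad direction, and its directions are Fatou disks. At a periodic type II point of the Fatou set, a direction with infinite orbit is a disk inside a Rivera domain. Fatou disks are disjoint from $\cT$. If there is no linear cycle, then no Fatou component contains two critical points. By (B5), the preimage of a Fatou disk is then a union of Fatou disks, so $\bff(\cT)\subset\cT$. This proves (1).

At a linear cycle, $\gamma(\cO)=n(\cO)=2$, and every periodic direction enters a Rivera domain containing a marked point. By (B5), the component $W$ of Claim 1 is an annulus of degree two. The rotation case is the non-parabolic case of Claim 2. A translation has $\nu=1$ and weight $2$. So $n(\Omega)=\gamma(\Omega)$ and \eqref{eq:burn} force $b=1$ and $n(\Omega)=2$. By (B3), $\Omega$ then has only two periodic points of type I, so $F$ fixes both.
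\end{proof}

\subsection{Limits of Fatou points}
There are quasiconformal homeomorphisms $h_t$ of the sphere, depending continuously on $t$, that conjugate $\cR$ to $f_t$ near the Julia sets and respect the labels \cite{McM88}. Fix a sequence $t=t_n\to0$, put $L=\log(1/t)$, and write $f=f_t$.

We identify $h_t(U_j)$ with $\D$ so that the return map is the Blaschke product $B$ with $re^{i\varphi}=\lambda_j(t)$. We identify each other component $h_t(V)$ with $\D$ by its first landing map to some $h_t(U_j)$. In these coordinates, $f$ acts by the identity or by $B$, and $h_t\circ\psi_V=\eta$ on the circle. Since $1-|\lambda_j(t)|$ is semi-algebraic, it is at least $t^C$, so \S\ref{sec:bl} applies. We can thus speak of the edges and precenters of $V$. Taken together, the precenters are the iterated $\bff$-preimages of the $\alpha_j$.

Let $u=u_n\in h_t(V)$ be at hyperbolic distance $O(L)$ from $0\in\D$. Let $\rho$ be its Euclidean distance in the dynamical plane to the Julia set of $f$. By Taylor's formula, $h_t(V)$ contains a Euclidean disk of radius $t^C$ about the point corresponding to $0$. By the Koebe theorem, $\log\rho$ and $\log\max(|u-a|,\rho)$ are Lipschitz for the hyperbolic metric. Hence $t^C\le\rho\le t^{-C}$ and $|u|\le t^{-C}$. We define a point $\beta(u)$ of the Berkovich line by
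$$
\|z-a\|_{\beta(u)}=\lim\,\max(|u-a(t)|,\rho)^{1/L},\qquad a\in\Bbbk.
$$
Equivalently, for each $P\in\Bbbk(z)$, the function $|P|^{1/L}$ tends to $\|P\|_{\beta(u)}$ in measure on the hyperbolic unit ball about $u$. The second description shows that $\beta(u)$ is a multiplicative seminorm and does not depend on the coordinate. We record four properties.

\begin{itemize}
\item[(K1)] We have $\beta(f(u))=\bff(\beta(u))$. Points at distance $o(L)$ have the same image under $\beta$, and the image of a geodesic of length $O(L)$ is a path. This follows from the two descriptions, since $f$ maps the unit ball about $u$ into the unit ball about $f(u)$ and covers a definite part of it.

\item[(K2)] If $u\in\Bbbk$, then the direction of $u$ at $\beta(u)$ is a Fatou disk. Indeed, it contains no iterated preimage of $\infty$, and (B4) applies.

\item[(K3)] Suppose that two directions at a type II point $x$ meet the Julia set, and that $\beta(u)$ lies in a direction $v$ at $x$. Then $u\to v$ in the sphere at $x$. Indeed, the Julia set of $f$ is a continuum of definite diameter in this sphere. So the Riemann maps centered at $u$ form a normal family, and they tend to $v$ in measure on the unit ball.

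\item[(K4)] Let $I$ be the segment of points with center $a\in\Bbbk$ and radius $e^{-\tau}$, where $\tau$ lies between rational numbers $\tau_1<\tau_2$. Its \emph{ramp} $\chi$ is the function $-\log\|z-a\|$ truncated to $[\tau_1,\tau_2]$. Let $\chi_n$ be the same truncation of $-L^{-1}\log|z-a(t)|$ on $\widehat\C$. Then $\chi_n$ has total energy $O(1/L)$, so it is slow on each Fatou component. By (H2), $\widetilde\chi_n(u)\to\chi(\beta(u))$.
\end{itemize}

We say that a sequence of paths \emph{passes through} $\xi$ at $u$ if $u$ lies on it and $\beta(u)=\xi$. An irrational value of $\chi$ is taken only once, at a type III point of $I$. Apply the intermediate value theorem to $\widetilde\chi_n$. It shows that if $\chi\circ\beta$ has different values at the two ends of a path, then the path passes through uncountably many type III points of $I$.

\subsection{Hairs}
In the coordinate of $h_t(U_j)$, we define a point $w\in[0,c]$ as follows. If $p_j$ is a root of unity, let
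$$
w=1-s,\qquad s=\max(1-c,\ |e^{i\varphi}-p_j|).
$$
Note that $s$ is comparable to a positive power of $t$. Otherwise, let $w=0$. For $l\in\Z$, put
$$
y_{j,l}=\beta(e^{il\varphi}w),\qquad \sigma_{j,l}=\beta(e^{il\varphi}[w,c]),\qquad y_j=y_{j,0}.
$$
We call the paths $\sigma_{j,l}$ \emph{hairs}. By \eqref{eq:hyp}, $\bff^{k_j}$ maps $\sigma_{j,l}$ onto $\sigma_{j,l+1}$, and some iterate fixes $\beta(e^{il\varphi}[0,w])$ pointwise. In particular, $y_{j,l}$ is periodic. If $|p_j|<1$, then the hairs are points.

\begin{lem}\label{lem:hair}
\begin{enumerate}
\item Every direction at $y_{j,l}$ that meets $\sigma_{j,l}$ has an infinite orbit.
\item If a point of $\sigma_{j,l}$ eventually lands in the closure of a wandering disk at $\cO$, then $y_j\in\cO$. In particular, if $p_j\neq0$, then $y_j$ lies in the cycle that captures $c_j$.
\end{enumerate}
\end{lem}
\begin{proof}
We first show that no non-degenerate segment lies in $\sigma_{j,l}$ for infinitely many $l$. Suppose that one does, and let $\chi$ be the ramp of a part of it. Let $w'\in[w,c]$ be at hyperbolic distance $\sqrt L$ from $w$. By (H1) and (K4), for each of these $l$ the energy of $\widetilde\chi_n$ in the unit neighborhood of $e^{il\varphi}[w',c]$ is at least $\epsilon/L$, where $\epsilon>0$ does not depend on $l$. On the other hand, as the hairs are non-degenerate, $|e^{il\varphi}-e^{il'\varphi}|/(1-w)$ is bounded below for fixed $l\neq l'$. So any finite number of these neighborhoods are disjoint. This contradicts $D(\widetilde\chi_n)=O(1/L)$.

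If a hair entered a preperiodic direction, then a later hair would enter a direction fixed by an iterate of $\bff^{k_j}$. This iterate maps a short initial segment in that direction over itself. So the segment would lie in infinitely many hairs. This proves (1).

In (2), suppose that $y_j\notin\cO$. Wandering disks contain no periodic point. So for all large $l$, the hair $\sigma_{j,l}$ contains one of the finitely many segments from the cycle of $y_j$ to $\cO$. This is again impossible. The last assertion follows from (K2), since $\beta(c_j)\in\sigma_{j,0}$.
\end{proof}

\section{Boundedness and the obstructed boundary}\label{sec:ob}

We now turn the degeneration of \S\ref{sec:be} into a separating graph for the center $\cR$. We treat separately the cases without and with a linear cycle (Propositions \ref{prop:nolin} and \ref{prop:lin}). We then prove the converse and deduce the theorems.

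\subsection{A separation principle}
Let $\chi$ be the ramp of a segment $I\subset\cT$. By (K2), we have $\chi(z)=\chi(\beta(z))$ for every precenter $z$.

\begin{defn}
Let $V$ be a Fatou component of $\cR$, and let $A\subset\R/\Z$ be finite. We say that $\chi$ \emph{has steps at $A$ in $V$} if
\begin{itemize}
\item $\chi_n\circ h_t\circ\psi_V$ converges in $L^1(\R/\Z)$ to a function that is constant on each component of the complement of $A$; and
\item these constants include the value of $\chi$ at each non-periodic precenter of $V$.
\end{itemize}
\end{defn}

By Lemma \ref{lem:trace}, if $\chi$ is constant on the precenters of $V$, then it has steps at $A=\emptyset$.

\begin{prop}\label{prop:sep}
Suppose that $\chi$ has steps at $A_V$ in each $V$, and that all but finitely many $A_V$ are empty. Then the union $\Gamma$ of the internal rays of the components $V$ at the angles $A_V$ separates the sphere.
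\end{prop}
\begin{proof}
Let $\Phi_n$ be the function that equals $\chi_n\circ h_t$ on the Julia set of $\cR$ and is its harmonic extension in each Fatou component. Since $h_t$ is quasiconformal, $\chi_n\circ h_t\in W^{1,2}(\widehat\C)$. Harmonic replacement changes this function by an element of $W^{1,2}_0(V)$ in each $V$ and lowers the energy. Hence $\Phi_n\in W^{1,2}(\widehat\C)$.

Let $D_V$ be the energy of $\chi_n$ in $h_t(V)$, so that $\sum_VLD_V\le C$. Let $a_{V,k}$ be the spherical area of $\psi_V(E_k)$. A point of $\psi_V(E_k)$ needs at least $k-C$ iterates to reach a fixed small neighborhood of the postcritical set. Since $\cR$ is hyperbolic, $\sum_Va_{V,k}$ therefore decays exponentially in $k$. By Lemma \ref{lem:layer} and the Cauchy--Schwarz inequality, for any set $\mathcal P$ of pairs $(V,k)$,
$$
\sum_{(V,k)\in\mathcal P}\int_{\psi_V(E_k)}|\nabla\Phi_n|\le C\sum_{(V,k)\in\mathcal P}(a_{V,k}\,kLD_V)^{1/2}\le C\sum_k\Big(k\sum_{V:(V,k)\in\mathcal P}a_{V,k}\Big)^{1/2}.
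$$
The right side does not depend on $n$, and it is arbitrarily small if $\mathcal P$ omits a large finite set. By hypothesis, $\Phi_n$ converges in $C^1$ on each $\psi_V(E_k)$. The Julia set has zero area. Hence $\Phi_n$ converges in $W^{1,1}(\widehat\C)$ to a function $\Phi$. In each $V$, this function is the Poisson integral of the limiting step function.

Let $\Phi'$ be the function that is constant on each component of each $V\setminus\Gamma$ and has the same boundary values. Then $\Phi'=\Phi$ outside finitely many $V$. In each of those, $(\Phi'-\Phi)\circ\psi_V$ is smooth on $\overline{\D}$ away from the radii at the angles $A_V$, and vanishes on the circle. So the product of $(\Phi'-\Phi)|_V$ with any smooth function supported away from $\Gamma$ lies in $W_0^{1,2}(V)$. It follows that $\Phi'\in W^{1,1}_{\mathrm{loc}}(\widehat\C\setminus\Gamma)$, and its gradient vanishes almost everywhere.

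If $\widehat\C\setminus\Gamma$ were connected, then $\Phi'$ would be constant. So $\chi$ would take a single value on all non-periodic precenters. But some $\alpha_j$ is non-exceptional, since otherwise $\bff$ would be conjugate to $z^2$. By (B4), $\chi$ would then be constant on the Julia set of $\bff$. This is impossible, as $I\subset\cT$.
\end{proof}

\subsection{Degenerations without a linear cycle}
\begin{prop}\label{prop:nolin}
If $\bff$ has no linear cycle, then $p$ is separating.
\end{prop}
\begin{proof}
Let $N$ be sufficiently divisible. If $\cT$ contains a periodic point of type III, let $I\subset\cT$ be a short segment around it, with center $a$, that is fixed pointwise by $\bff^N$. On the round annulus corresponding to $I$, the quotient $(f^N(z)-a)/(z-a)$ tends to a non-zero constant. So each fixed iterate of $f^N$ is injective on the annulus corresponding to any interior segment of $I$. If $\cT$ contains no such point, let $I\subset\cT$ be arbitrary. Let $\chi$ be the ramp of $I$.
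\smallskip

\noindent\textbf{Claim:} Let $\xi\in I$ be a type III point outside the grand orbits of the $y_j$. Suppose that an edge of $V$ passes through $\xi$ at $u$. Then $V$ is in the cycle of some $U_j$ for which $p_j$ is a root of unity, and $u$ is at bounded distance from a segment $e^{il\varphi}[0,w]$.
\begin{proof}[Proof of Claim]
Let $G$ be a high iterate of $f^N$. By \eqref{eq:hyp}, $G(u)$ lies in a periodic component, at bounded distance from a point $u'$ of a radius $e^{il\varphi}[0,c]$. By Proposition \ref{prop:count}(1), the forward orbit of $\xi$ stays in $\cT$. By the same proposition and Lemma \ref{lem:hair}(1), a hair $\sigma_{j,l}$ can meet $\cT$ only at $y_{j,l}$. Hence $u'\in e^{il\varphi}[0,w]$ and $w\neq0$.

Thus $\beta(u')$ is a periodic type III point of $\cT$. So $I$ was chosen in the first way, and $\beta(u')=\xi$. The map $G$ moves $u'$ a bounded distance. By (H3), there is a point $u''$ at bounded distance from $u'$ with $G(u'')=G(u)$. Since $\beta(u'')=\xi=\beta(u)$, property (K3) places $u$ and $u''$ in an annulus on which $G$ is injective. So $u=u''$.
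\end{proof}

If $V$ is not as in the claim, then $\chi$ has equal values at the two ends of each edge of $V$. So it has steps at $\emptyset$.

Let $V$ be as in the claim, with $p_j=e^{2\pi i\theta}$ of order $q$. We apply Lemma \ref{lem:caps} with $s=1-w$. A point of $X$ at bounded distance from $e^{il\varphi}[0,w]$ is at bounded distance from $e^{il\varphi}w$, so $\beta$ sends it into the orbit of $y_j$. By the claim, $\chi\circ\beta$ is therefore constant along each piece of an edge that lies in $X$. Follow a chain of edges from a non-zero precenter to $0$. We see that the precenter is within $O(s)$ of some $\zeta_l$ with $0\le l<q$, and that $\chi$ takes on it the value $\chi(\beta(\zeta_lw))$.

Define $\chi'$ to be this value on $\Delta_l(s^{2/3})$ for $0\le l<q$, and to be $\chi(\beta(0))$ outside the sets $\Delta_l(s^{1/3})$. In between, interpolate linearly in $\log|z-\zeta_l|$. Then $\chi'$ is slow. By (H2) and (K4), Lemma \ref{lem:trace} applies to $\chi_n-\chi'$. Together with Lemma \ref{lem:arcs}(1), it shows that $\chi$ has steps at $A_\theta$ in $V$.

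By Proposition \ref{prop:sep}, $\Gamma(p)$ separates the sphere.
\end{proof}

\subsection{Degenerations with a linear cycle}
Suppose now that $\bff$ has a linear cycle $\cO$. We label the two critical points that it captures as $c_1$ and $c_2$.

\begin{prop}\label{prop:lin}
We have $p_1p_2=1$. There are rational numbers $\theta\neq0$, with $e^{2\pi i\theta}$ arbitrarily close to $p_1$, such that
\begin{equation}\label{eq:touch}
\psi_{U_1}(a)=\psi_{U_2}(-a)
\end{equation}
for all $a\in A_\theta$. If $p_1$ is not a root of unity, this holds for every rational $\theta$ with $e^{2\pi i\theta}$ sufficiently close to $p_1$.
\end{prop}
\begin{proof}
\textbf{The set up.}
By Lemma \ref{lem:hair}, $y_1,y_2\in\cO$. For $j=1,2$, the path $\beta([0,w])$ from $\beta(\alpha_j)$ to $y_j$ is fixed pointwise by an iterate. So it can leave a point of $\cO$ only in a periodic direction. By Proposition \ref{prop:count}(2) and (K2), $\alpha_j$ lies in a Rivera domain adjacent to $y_j$. Thus the two marked cycles in that proposition are those of $\alpha_1$ and $\alpha_2$. They have the same period $k$.

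Put $F=\bff^k$; we use the same letter for $f^k$. Let $G=F^N$, where $N=1$ in the rotation case and $N$ is sufficiently divisible in the translation case. The following estimates are made at $y_1$, and they hold equally at $y_2$.

Choose a coordinate in which the two marked points adjacent to $y_1$ are $\alpha_1=0$ and $\infty$. Then $F$ fixes the axis from $0$ to $\infty$ pointwise. Its tangent maps there are $z\mapsto p_1z=z/p_2$, so $p_1p_2=1$. In the rotation case, we rescale so that $y_1$ is the Gauss point, and put $\vartheta=1$. In the translation case, $F$ permutes $\partial\Omega$ transitively by an isometry. So after rescaling, the points of $\partial\Omega$ have centers of norm $1$ and a common radius $\|\vartheta\|$, where $\vartheta$ is a positive power of $t$.

The function $G(z)/z$ has no zeros or poles in these Rivera domains, and it reduces to a non-zero constant at each of their boundary points. So its zeros and poles lie in finitely many directions at these points, with as many zeros as poles in each. Choose a point $z_h\in\Bbbk$ in each such direction, and let $Z$ be the set of the $z_h(t)$.

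For a small fixed $\epsilon>0$, the function $\log(G(z)/z)$ is constant up to $O(t^\epsilon\vartheta)$ on the circle $|z-z_h|=t^\epsilon\vartheta$. This is because the tangent map is a rotation or a translation. Let $P_h$ be the negative part of its Laurent series on this circle. By Cauchy's estimate, $|P_h(z)|\le Ct^{2\epsilon}\vartheta^2/|z-z_h|$ for $|z-z_h|\geq2t^\epsilon\vartheta$. Moreover,
$$
\log\frac{G(z)}{\Lambda z}=\sum_h\big(P_h(z)-P_h(0)\big),\qquad \Lambda=\lambda_1^N.
$$
Hence
\begin{equation}\label{eq:G}
|G(z)-\Lambda z|\le\frac{Ct^{2\epsilon}\vartheta^2}{\dist(z,Z)}\quad\text{if } |z|\asymp1 \text{ and }\dist(z,Z)\geq2t^\epsilon\vartheta.
\end{equation}
Letting $z\to\infty$ gives $(\lambda_1\lambda_2)^N=1+O(t^{2\epsilon}\vartheta^2)$, and so $\lambda_1\lambda_2=1+O(t^{2\epsilon}\vartheta^2)$. Comparing \eqref{eq:G} with the tangent map gives $|\Lambda-1|\asymp\vartheta$. Therefore both Blaschke products satisfy
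\begin{equation}\label{eq:scales}
\delta=O(t^{2\epsilon}\vartheta^2),\qquad 1-w\asymp\vartheta,\qquad |\zeta_l-\zeta_{l'}|\geq\vartheta/C\quad\text{for fixed } l\neq l'.
\end{equation}
Also, any fixed finite set of the points $\zeta_l$ has opposite cyclic orders for the two products.

These conclusions hold for every sequence $t_n$. We now choose $t_n$ so that there are integers $M=M_n$ with
\begin{equation}\label{eq:M}
|\Lambda^M-1|\asymp\vartheta/L^2.
\end{equation}
In the rotation case, take $M\to\infty$ with $|p_1^M-1|\le2\pi/M$, and define $t$ by $L^{-2}=|p_1^M-1|$. Then $M=O(L^2)$. In the translation case, use the intermediate value theorem to solve $(M-L^{-2})|\arg\Lambda|=2\pi$. Then $M\asymp1/\vartheta$. In both cases, $|\Lambda|^M=1-o(t^\epsilon\vartheta)$.

For each of the two cycles, call the part of $e^{il\varphi}[w,c]$ on which $1-|z|\le\vartheta/L^4$ its \emph{tip}. The remaining part has hyperbolic length $O(\log L)$, so $\beta$ is constant on it.
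\smallskip

\noindent\textbf{Claim 1:} For $j=1,2$ and $l\in\Z$, the tip converges to a single point $v_{j,l}$ of the sphere at $y_{j,l}$. Consequently, $\sigma_{j,l}\subset\{y_{j,l}\}\cup v_{j,l}$.
\begin{proof}[Proof of Claim 1]
Take $j=1$. Suppose that $|z|\asymp1$, and that $|z|$ differs from each $|z_h|$ by at least $\vartheta/L^3$. Then
$$\sum_{0\le\mu<M}\frac1{\dist(\Lambda^\mu z,Z)}=O(L^5/\vartheta).$$
In the rotation case, this holds because $M=O(L^2)$. In the translation case, it holds because the points $\Lambda^\mu z$ make one turn in steps comparable to $\vartheta$. Summing the errors in \eqref{eq:G} inductively, we get $G^M(z)=\Lambda^Mz+o(t^\epsilon\vartheta)$. So $G^M$ moves $z$ by $O(\vartheta/L^2)$.

The same summation, applied to \eqref{eq:rot} and \eqref{eq:scales}, gives $B^{NM}(z)=\Lambda^Mz+o(t^\epsilon\vartheta)$ when $1-|z|=\vartheta/L^3$. By \eqref{eq:M}, the hyperbolic displacement of such points under $B^{NM}$ tends to infinity. By (H4), so does the displacement of all points with $1-|z|\le\vartheta/L^3$.

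Let $Q$ be a compact set in the sphere at $y_{1,l}$ that avoids the periodic directions. Suppose that a point of the tip lies in $Q$, at distance at least $\vartheta/(CL)$ from the Julia set. At bounded hyperbolic distance from it, there is a point to which both of the preceding paragraphs apply. By the first, $G^M$ moves this point a hyperbolic distance $o(1)$. By the second, this distance tends to infinity. This is a contradiction.

So within $Q$, the tip is at distance $o(\vartheta/L)$ from the Julia set. Its hyperbolic length is $O(L)$, so its Euclidean length within $Q$ is $o(\vartheta)$. Its Hausdorff limit in the sphere is therefore a point. The last assertion follows from (K3).
\end{proof}

Since $c_j\in W$ and $W$ is not a disk, (K2) gives $\beta(c_j)\in W$. So the hairs are non-degenerate, and the tangent map of $F$ sends $v_{j,l}$ to $v_{j,l+1}$. For large $l$, the direction $v_{j,l}$ is a wandering disk that meets $F^l(W)$, so it equals $F^l(W)$. The tangent maps along $\cO$ are injective. Hence $v_l:=v_{1,l}=v_{2,l}$ for all $l\in\Z$, the annulus $W$ begins in the direction $v_0$, and $F(W)=v_1$.

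Fix $l\geq0$, and let $W_l$ be the component of $F^{-l}(W)$ that begins in the direction $v_{-l}$. No critical value has an iterate in $W$, and the local degree along $\cO$ is one. So $F^l:W_l\to W$ is bijective. The segment between the two boundary points of $W_l$ lies in $\cT$, and it shares an initial part with $\sigma_{1,-l}$ and $\sigma_{2,-l}$. Let $I$ be a segment in the interior of this part, and let $\chi$ be its ramp.
\smallskip

\noindent\textbf{Claim 2:} The only edges that pass through a type III point of $I$ are the central edges of level $l$ in $U_1$ and $U_2$.
\begin{proof}[Proof of Claim 2]
These two edges do pass through such points, by Lemma \ref{lem:caps}(1) with $s=1-c$.

Suppose that an edge passes through a type III point $\xi\in I$ at $u$. Some iterate $f^\mu$ maps it onto $B([0,r])=e^{i\varphi}[0,c^2]$ in some $h_t(U_j)$. Since $\xi$ is not preperiodic, $\bff^\mu(\xi)\in\sigma_{j,1}\setminus\{y_{j,1}\}$. In particular, $p_j\neq0$. By Lemma \ref{lem:hair}(2), $y_j\in\cO$, so $\cO$ captures $c_j$ and $j\in\{1,2\}$. By Claim 1, $\bff^\mu(\xi)\in v_1=F(W)$. So $\bff^\mu=F^{l+1}$, and $f^\mu(u)$ lies on the tip.

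Take a small disk about $v_1$ in the sphere at $y_{j,1}$, and consider the component of its $f^\mu$-preimage that contains the round annulus of $I$. This component has degree two, as $F^{l+1}:W_l\to v_1$ does. So it contains at most one $F^l$-preimage of $c_j$. It contains $u$ by (K3), and the disk contains the whole tip by Claim 1. Following the lift of the tip from $u$, we see that the edge goes through this preimage of $c_j$. By \eqref{eq:hyp} and \eqref{eq:scales}, $[0,r]$ contains no critical value of $F^l$, so only one lift goes through that point. Thus there is at most one edge for each $j$.
\end{proof}

\noindent\textbf{Common landing points.}
By Claim 2, $\chi$ has steps at $\emptyset$ in every $V\neq U_1,U_2$. In $U_1$ and $U_2$, apply Lemma \ref{lem:caps} with $s=1-c=O(t^\epsilon\vartheta)$. By \eqref{eq:scales}, the sets $\Delta_{l'}(Ks)$ that form $X$ are pairwise disjoint. So $\chi$ takes one value on the precenters in $\Delta_l(Ks)$, and the value $\chi(\beta(0))$ on all other precenters.

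Interpolate between the radii $t^{2\epsilon/3}\vartheta$ and $t^{\epsilon/3}\vartheta$, as in Proposition \ref{prop:nolin}. It follows that $\chi$ has steps at $\partial I_l$ in $U_1$ and at $\partial I'_l$ in $U_2$, where $I_l$ and $I_l'$ are the arcs of Lemma \ref{lem:arcs}(2) for the two Blaschke products. By Proposition \ref{prop:sep}, the four corresponding rays separate the sphere.

The two rays in $U_1$ have the same image under an iterate of $\cR$, and $\cR$ is locally injective near its Julia set. So they land at distinct points. The same holds in $U_2$. We conclude that
\begin{equation}\label{eq:pairs}
\psi_{U_1}(\partial I_l)=\psi_{U_2}(\partial I'_l)\qquad\text{for all } l\geq0.
\end{equation}

Let $a_l$ be the initial endpoint of $I_l$. Since $2a_{l+1}=a_l$, the angle $a_{l+1}$ equals the length of the arc from $a_{l+1}$ to $a_l$. That is,
\begin{equation}\label{eq:order}
a_{l+1}=\sum_{l'\,:\ \zeta_{l'}\in[\zeta_{l+1},\zeta_l)}|I_{l'}| .
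\end{equation}
So the arcs are determined by the limiting cyclic order of the $\zeta_l$. This order is reversed for $U_2$, and hence $I'_l=-I_l$.

The pairs \eqref{eq:pairs} have positive diameters tending to zero, so their union is infinite. Given $l$, choose a point of this union outside the $l$-th pair. The six rays to these three points form a theta graph. So the three points have opposite cyclic orders as seen from $U_1$ and from $U_2$. It follows that \eqref{eq:touch} holds on the set $A$ of all endpoints of the arcs $I_l$.
\smallskip

\noindent\textbf{Closing up.}
Choose rational numbers $\theta_n$ with $|2\pi\theta_n-\varphi|=o(\vartheta)$, where $\varphi=\arg\lambda_1(t_n)$. In the rotation case, any rational sequence with $e^{2\pi i\theta_n}\to p_1$ will do. By \eqref{eq:scales}, the denominators tend to infinity, and any fixed finite set of the points $e^{-2\pi il\theta_n}$ has the same cyclic order as the corresponding $\zeta_l$.

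The arcs cut out by $A_{\theta_n}$ have the lengths given in Lemma \ref{lem:arcs}(1), and they satisfy the analogue of \eqref{eq:order}. So they converge to the arcs $I_l$. Since $\sum|I_l|=1$, the cycle $A_{\theta_n}$ lies within $o(1)$ of $A$.

Let $a\in A_{\theta_n}$. By uniform continuity of $\psi_{U_1}$ and $\psi_{U_2}$, the $\cR^k$-orbits of $\psi_{U_1}(a)$ and $\psi_{U_2}(-a)$ stay within $o(1)$ of each other for all time. Since $\cR$ is expanding on its Julia set, the two points are equal.
\end{proof}

\subsection{Separating profiles are obstructed}
The following argument is a version of those in \cite{Pet99,Mak00,Tan02}.

\begin{prop}\label{prop:conv}
Every separating profile is obstructed.
\end{prop}
\begin{proof}
Let $p$ be separating, and take $f_n\in\widetilde\cH$ with multipliers $(1-1/n)p$. Suppose that $p_j=e^{2\pi i\theta}$ has order $q$. The critical values of the Koenigs map of the Blaschke model $B$ lie on $q$ equally spaced half-lines from $0$. So its local inverse at $0$ extends univalently to the $q$ sectors between them. The bisectors of these sectors give $q$ arcs from $0$, which $B$ permutes with rotation number $\theta$. Since $r^q\to1$, the map $B^q$ moves their points by $o(1)$ in the hyperbolic metric.

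Each arc therefore lands at a fixed point of $B^q$ on $\Sone$. If two of them landed together, then all would land at the fixed point of $B$. There $B$ would preserve their linear order, which is impossible. So they land at the points of $\eta(A_\theta)$.

Hence the conjugacy of Julia sets extends to a homeomorphism of the sphere that carries $\Gamma(p)$ to the union of these arcs. Let $\gamma_n$ be the image of a Jordan curve in $\Gamma(p)$. Both sides of that curve meet the Julia set of $\cR$. So the measure of maximal entropy of $f_n$ gives each side of $\gamma_n$ a positive mass independent of $n$.

Suppose that, after conjugation, a subsequence of $f_n$ converges to $g\in\Rat_d$. The measures of maximal entropy converge to that of $g$, which has no atoms \cite{Man88}. So the diameters of $\gamma_n$ and of the Julia sets are bounded below. The hyperbolic metric of each Fatou component thus dominates a fixed multiple of the spherical metric. It follows that a Hausdorff limit of $\gamma_n$ is a non-degenerate continuum of fixed points of an iterate of $g$. This is a contradiction.
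\end{proof}

\subsection{A characterization of the obstructed boundary}

\begin{proof}[Proof of Theorems \ref{thm:obs} and \ref{thm:bdd}]
The closed set $\partial^\infty\cH$ contains the separating profiles, by Proposition \ref{prop:conv}.

Conversely, let $p$ be obstructed. If $\bff$ has no linear cycle, then $p$ is separating, by Proposition \ref{prop:nolin}. Otherwise, let $\theta$ be as in Proposition \ref{prop:lin}. The set $A_{-\theta}=-A_\theta$ has at least two points. So by \eqref{eq:touch}, every profile whose first two coordinates are $e^{2\pi i\theta}$ and $e^{-2\pi i\theta}$ is separating. Such profiles accumulate at $p$. This proves Theorem \ref{thm:obs}.

Theorem \ref{thm:bdd} follows, since $\overline{\D}^m$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fin}]
For $j\neq j'$, let $K_{jj'}$ be the set of $\zeta\in\Sone$ such that every profile with $p_j=\zeta$ and $p_{j'}=\bar\zeta$ is obstructed. It is closed and semi-algebraic, so it is a finite union of points and closed arcs. Let $Y$ be the union of the sets $\{p:p_j\in K_{jj'},\ p_jp_{j'}=1\}$. The preceding proof shows that every obstructed profile is separating or lies in $Y$.

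Suppose that $\zeta\in K_{jj'}$ is not a root of unity. Consider the profile with $p_j=\zeta$, $p_{j'}=\bar\zeta$ and all other coordinates zero. It is obstructed but not separating. So Proposition \ref{prop:lin} applies to it, and shows that $\zeta$ is an interior point of $K_{jj'}$. Hence $Y$ is a finite union of sets of the two stated kinds.

For $S\subset\{1,\dots,m\}$ and $\omega\in(\Sone)^S$, let $P(\omega)$ be the set of profiles that agree with $\omega$ on $S$. Call $\omega$ \emph{minimal} if $P(\omega)\subset\partial^\infty\cH$, if $P(\omega)\not\subset Y$, and if no restriction $\omega'$ of $\omega$ to a smaller set has $P(\omega')\subset\partial^\infty\cH$. By Proposition \ref{prop:conv}, each separating profile outside $Y$ lies in $P(\omega)$ for some minimal $\omega$.

If $\omega$ is minimal, then its extension by zeros is obstructed and is not in $Y$. So this extension is separating. By minimality and Proposition \ref{prop:conv}, all coordinates of $\omega$ are then roots of unity. For each $S$, the minimal $\omega$ thus form a countable semi-algebraic set, and such a set is finite.
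\end{proof}

\end{document}
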